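\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\hbar}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}

\begin{document}
\title{{\bf On the realization of formal Lie $n$-algebroids}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Taylor expansion of a Lie $n$-algebroid at a point is a finite-dimensional Lie infinity algebra concentrated in degrees $\le 1$. We show that not every such algebra arises in this way, even up to quasi-isomorphism, so that Lie's third theorem fails as soon as degree $1$ is allowed. More precisely, we construct two commuting formal vector fields on $\R^5$ whose wedge product has a finite jet that belongs to no smooth Poisson structure. Hence Borel's theorem is false for Poisson structures, Lie algebroids, Courant algebroids and actions of $\R^2$. We also construct a smooth Poisson structure on $\R^3$ whose $20$-jet belongs to no analytic Poisson structure. In this last result the dimension is optimal. Both examples come from a Stokes phenomenon that formal deformation theory does not detect.
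\end{abstract}

{\small\noindent{\bf Keywords:} Lie $n$-algebroids, formal NQ-manifolds, Lie's third theorem, Poisson structures, Borel's theorem, Artin approximation, Stokes phenomenon.}

\tableofcontents

\section{Introduction}

\subsection{General background}

The field equations of the Poisson sigma model say that a bundle map is a morphism of Lie algebroids, or equivalently of Q-manifolds \cite{BKS}. Bonavolont\`a and Poncin \cite{BP13} extended the underlying dictionary to all degrees: Lie $n$-algebroids, defined by an anchor and brackets, are the same as split NQ-manifolds, and the two notions of morphism agree. A third language is Kontsevich's formal supergeometry \cite{Kon03}, in which a homological vector field given by power series is the same as a Lie infinity algebra.

One passes from the first two languages to the third by Taylor expansion. At each point, a Lie $n$-algebroid determines a finite-dimensional Lie infinity algebra concentrated in degrees $\le 1$, whose degree $1$ part is the tangent space of the base. Perturbative field theory and formal normal form theory work with this algebra. Our subject is the passage in the opposite direction:
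\begin{quote}
\emph{Is every finite-dimensional Lie infinity algebra in degrees $\le1$ the Taylor expansion of a Lie $n$-algebroid, at least up to quasi-isomorphism?}
\end{quote}

This question is the first step of Lie's third theorem for such algebras. In degrees $\le 0$ the step is empty, and Rogers and Wolfson \cite{RW24}, building on Henriques \cite{Hen08}, proved that every algebra of finite type integrates to a finite-dimensional Lie $\infty$-group. A smooth Lie $n$-algebroid can be integrated locally \cite{SS20}, and higher Lie groupoids can be differentiated \cite{LRWZ,CdH26}. In the presence of a degree $1$ part, what remains is to replace power series by smooth functions. Borel's theorem does this for any single tensor, but it does not preserve the equation $Q^2=0$.

For analytic equations that contain no derivatives of the unknowns, a formal solution can be approximated to any order by convergent ones \cite{Art68}, and is the Taylor series of a smooth one \cite{Tou76}. There is no such theory for arbitrary partial differential equations, see \cite{DL84}. The Jacobi identity is a very special equation, however: by the splitting theorem it has no local invariants along the leaves. The theory of normal forms \cite{Wei83,DZ05} compares formal, smooth and analytic \emph{equivalence} of given structures, whereas our question is about \emph{existence}. The closest earlier work known to us is that of Cerveau and Garba Belko \cite{CGB18}, who study the smooth realization of Lie algebras of formal vector fields and of groups of formal diffeomorphisms. We know of no earlier counterexample for Poisson structures, for Lie algebroids, or for actions of finite-dimensional Lie algebras.

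\subsection{Main results and structure}

We answer the question in the negative. In fact, already at a finite order, the inclusions
$$\{\text{jets of analytic structures}\}\subset\{\text{jets of smooth structures}\}\subset\{\text{jets of formal structures}\}$$
are both strict for Poisson structures.

Section 2 fixes the notion of realization. We observe that a formal Lie $n$-algebroid without anchor is always realizable, {\bf Proposition \ref{NoAnchor}}, and we construct the formal cocycle from which all our examples are built.

Section 3 contains the obstruction. We exhibit bivector fields, depending on a parameter $\h$, that satisfy the Jacobi identity up to an arbitrarily high power of $\h$, and we prove that no Poisson structure lies within $O(\h^3)$ of them, see {\bf Proposition \ref{Core}}.

The main results are in Section 4. There are commuting formal vector fields $X_1,X_2$ on $\R^5$ such that no smooth Poisson structure has the $200$-jet of $X_1\wedge X_2$, see {\bf Theorem \ref{Smooth}}. Consequently, every manifold of dimension $\ge4$ carries a formal Poisson structure in Kontsevich's sense that is not the expansion of a smooth family of Poisson structures, {\bf Corollary \ref{Family}}. In every dimension $\ge3$, and in no smaller one, some smooth Poisson structure has a $20$-jet that is not the jet of an analytic one, see {\bf Theorem \ref{Analytic}}. Finally, a $7$-dimensional Lie infinity algebra is not quasi-isomorphic to the Taylor expansion of any Lie $n$-algebroid, whatever $n$ and whatever the base, see {\bf Theorem \ref{LieIII}}. Non-realizable formal AKSZ targets exist in every degree $n\ge1$, {\bf Corollary \ref{AKSZ}}.

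The ingredients of the obstruction are classical: Witten's differential $\h\,d+d\Phi$ \cite{Wit82}, the Stokes phenomenon for exponential integrals \cite{Pha83}, Vorobjev's coupling data \cite{Vor01}, and the homotopy equation for algebroid paths \cite{CF03}. We prove what we need of them.

\section{Formal Lie $n$-algebroids}

\subsection{Taylor expansions of NQ-manifolds}

Following \cite{BP13}, we view a Lie $n$-algebroid over $M$ as a graded vector bundle $E=\oplus_{i=1}^nE_{-i}$ with a degree $1$ derivation $Q$ of $\Gamma(\odot E^*)$ that squares to $0$. We normalize the anchor $\rho:E_{-1}\to TM$ by $(Qf)(e)=\rho(e)f$. We will use two consequences of $Q^2=0$, see \cite[Theorem 2 and its proof]{BP13}: the anchor vanishes on the image of the unary bracket $\ell_1:E_{-2}\to E_{-1}$, and the module $\rho(\Gamma(E_{-1}))$ is closed under the bracket of vector fields.

\begin{defi}
A \emph{formal Lie $n$-algebroid} on $\R^d$ is a continuous degree $1$ derivation $Q$ of $\R[[x^1,\dots,x^d]]\otimes\odot E^*$ with $Q^2=0$, where $E=\oplus_{i=1}^nE_{-i}$ is a finite-dimensional graded vector space. It is \emph{realizable} if it is isomorphic to the Taylor expansion of a Lie $n$-algebroid at some point.
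\end{defi}

Such a derivation is the same as a Lie infinity structure on the graded space $\fl$ with $\fl^1=\R^d$ and $\fl^{1-i}=E_{-i}$. Lie infinity morphisms correspond to continuous morphisms of differential graded algebras in the opposite direction \cite[Section 4]{Kon03}. We denote by $\fl_x$ the Lie infinity algebra obtained by expanding a Lie $n$-algebroid at $x\in M$. Up to signs, its underlying complex is
\begin{equation}\label{Tangent}
E_{-n,x}\stackrel{\ell_1}{\longrightarrow}\dots\stackrel{\ell_1}{\longrightarrow}E_{-1,x}\stackrel{\rho}{\longrightarrow}T_xM .
\end{equation}

\noindent{\bf Example 1.} Commuting formal vector fields $X_1,X_2$ on $\R^d$ define a formal Lie algebroid of rank $2$, with $Q=\xi^1X_1+\xi^2X_2$. They also define a formal Poisson structure $X_1\wedge X_2$. Indeed, a bivector field $Y_1\wedge Y_2$ is Poisson if and only if $Y_1\wedge Y_2\wedge[Y_1,Y_2]=0$.\medskip

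Any failure of realizability must be caused by the anchor.

\begin{prop}\label{NoAnchor}
A formal Lie $n$-algebroid with vanishing anchor is realizable.
\end{prop}

\begin{proof}
In this case $Q$ is linear over functions. Hence $Q^2=0$ is a system of quadratic equations, without derivatives, for finitely many structure functions. By Tougeron's theorem \cite{Tou76}, every formal solution of a system of real analytic equations is the Taylor series of a smooth solution.
\end{proof}

\subsection{A formal twisted cocycle}

In two variables $w,z$, set
\begin{equation}\label{Phi}
\Phi=-w^2-w^4z^2,\qquad c_0=(1+2w^2z^2)\,dw+w^3z\,dz,\qquad\text{so that}\qquad d\Phi=-2w\,c_0 .
\end{equation}
We give $w,dw$ the weight $1$ and $z,dz$ the weight $-1$. The \emph{degree} of a polynomial form is the largest total degree of its coefficients.

\begin{lem}\label{Cocycle}
There are polynomial $1$-forms $c_1,c_2,\dots$ with real coefficients, such that $c_k$ has weight $1-2k$ and degree $\le 4+6k$, and such that $c=\sum_{k\ge0}\h^kc_k$ satisfies
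\begin{equation}\label{Closed}
\h\,dc+d\Phi\wedge c=0 .
\end{equation}
\end{lem}

\begin{proof}
Since $d\Phi\wedge c_0=0$, we have to solve $d\Phi\wedge c_{k+1}=-dc_k$ for $k\ge0$. The form
$$\kappa=-4wz^3\,dw+(1-2w^2z^2)\,dz$$
has weight $-1$ and degree $4$, and $c_0\wedge\kappa=dw\wedge dz$. Suppose that $dc_k=2w\,e_k\,dw\wedge dz$ for some polynomial $e_k$. This holds for $k=0$, as $dc_0=-w^2z\,dw\wedge dz$. For any polynomial $h(z)$, the form
$$c_{k+1}=e_k\kappa+h(z)\,c_0$$
then satisfies $d\Phi\wedge c_{k+1}=-dc_k$. Write $d(e_k\kappa)=G\,dw\wedge dz$. Modulo $w$, we have $d(hc_0)\equiv-h'\,dw\wedge dz$. Therefore the choice $h(z)=\int_0^zG(0,s)\,ds$ makes $dc_{k+1}$ divisible by $w$, and the induction continues.

The weights of $e_k,G,h$ are $-2k$, $-1-2k$, $-2-2k$. If $c_k$ has degree $\le\delta$, their degrees are at most $\delta-2$, $\delta+1$, $\delta+2$. So $c_{k+1}$ has weight $-1-2k$ and degree $\le\delta+6$.
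\end{proof}

The conditions on weight and degree imply that $c_k$ is a linear combination of the monomials
\begin{equation}\label{Monomials}
w^az^{a+2k}\,dw\quad(a\le 2k+2)\qquad\text{and}\qquad w^az^{a+2k-2}\,dz\quad(a\le 2k+3).
\end{equation}

\section{An obstruction beyond all orders}

We treat a real and a complex case together. Let $\K$ be $\R$ or $\C$. If $\K=\C$, all tensor fields are holomorphic. Paths always have a real parameter.

\subsection{Parallel transport in a Poisson manifold}

Let $B\subset\K^2$ and $F\subset\K^m$ be open, with coordinates $x=(x_1,x_2)$ and $y$. Let $\Pi$ be a Poisson structure on $B\times F$ such that $f=\{x_1,x_2\}$ vanishes nowhere. Define
\begin{equation}\label{Coupling}
H_1=f^{-1}\{\,\cdot\,,x_2\},\qquad H_2=f^{-1}\{x_1,\,\cdot\,\},\qquad \nu=\Pi-f\,H_1\wedge H_2 .
\end{equation}
Then $H_jx_i=\delta_{ij}$, and $\nu$ is tangent to the fibers $\{x\}\times F$. We write $\nu^\sharp\alpha=\nu(\alpha,\cdot\,)$, and we denote the differential along the fibers by $d_y$. The next lemma is a special case of Vorobjev's structure equations \cite{Vor01}.

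\begin{lem}\label{Structure}
We have $[H_1,H_2]=f^{-2}\nu^\sharp d_yf$ and $\mathcal L_{H_1}\nu=\mathcal L_{H_2}\nu=0$.
\end{lem}

\begin{proof}
The Hamiltonian vector fields $\{x_1,\cdot\,\}$ and $\{x_2,\cdot\,\}$ are $fH_2$ and $-fH_1$. Their bracket is $\{f,\cdot\,\}$, that is,
$$f^2[H_1,H_2]+f(H_1f)H_2-f(H_2f)H_1=f(H_1f)H_2-f(H_2f)H_1+\nu^\sharp df .$$
This gives the first formula. Next,
$$0=\mathcal L_{fH_2}\Pi=f\,\mathcal L_{H_2}\nu+\big(\nu^\sharp df-f^2[H_1,H_2]\big)\wedge H_2=f\,\mathcal L_{H_2}\nu .$$
Exchanging $x_1$ and $x_2$ gives the claim for $H_1$.
\end{proof}

A path $\gamma$ in $B$ is lifted to $B\times F$ by integrating $\sum_j\dot\gamma^jH_j$. Consider a smooth family of paths $\gamma_\varrho:[0,1]\to B$ with fixed endpoints. Let $T_{\varrho,\tau}$ be the transport from the fiber over $\gamma_\varrho(0)$ to the fiber over $\gamma_\varrho(\tau)$, where it is defined. Let $A_{\varrho,\tau}$ be its differential, and set $J=\p_\varrho\gamma^1\,\p_\tau\gamma^2-\p_\varrho\gamma^2\,\p_\tau\gamma^1$. The connection $H$ need not be flat, but its holonomy can be compensated by moving the initial point.

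\begin{lem}\label{Homotopy}
Let $y(\varrho)$ be a curve in the initial fiber whose lifts exist on $[0,1]$, and suppose that
\begin{equation}\label{ODE}
y'(\varrho)=-\nu^\sharp_{y(\varrho)}\int_0^1J\,A_{\varrho,\tau}^*\big(f^{-2}d_yf\big)\,d\tau ,
\end{equation}
where $f^{-2}d_yf$ is evaluated along the lift. Then $T_{\varrho,1}(y(\varrho))$ does not depend on $\varrho$.
\end{lem}

\begin{proof}
Write $H_j=\p_{x_j}+h_j$ with $h_j$ vertical. Set $S=T_{\varrho,\tau}(y(\varrho))$ and $\xi=\p_\varrho S-\sum_j\p_\varrho\gamma^j\,h_j$. Differentiating $\p_\tau S=\sum_j\p_\tau\gamma^j\,h_j$ with respect to $\varrho$, we find
$$\p_\tau\xi=\sum_j\p_\tau\gamma^j\,(d_yh_j)\,\xi+J\,[H_1,H_2] .$$
The homogeneous part of this equation is solved by $A_{\varrho,\tau}$. Since the endpoints are fixed, $\xi=y'(\varrho)$ at $\tau=0$ and $\xi=\p_\varrho S$ at $\tau=1$. Hence
$$\p_\varrho\big(T_{\varrho,1}(y(\varrho))\big)=A_{\varrho,1}\Big(y'(\varrho)+\int_0^1J\,A_{\varrho,\tau}^{-1}[H_1,H_2]\,d\tau\Big).$$
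By Lemma \ref{Structure}, transport preserves $\nu$. Thus $\nu^\sharp$ at $S$ equals $A_{\varrho,\tau}\,\nu^\sharp_{y(\varrho)}A_{\varrho,\tau}^*$, and
$$A_{\varrho,\tau}^{-1}[H_1,H_2]=\nu^\sharp_{y(\varrho)}A_{\varrho,\tau}^*(f^{-2}d_yf).$$
The claim follows.
\end{proof}

\noindent{\bf Remark 1.} The lemma is a coordinate form of the homotopy equation for cotangent paths \cite{CF03}, that is, of the equations of the Poisson sigma model on a square \cite{BKS}. For us the point is that (\ref{ODE}) involves only the transpose of $A_{\varrho,\tau}$. The inverse of $A_{\varrho,\tau}$ will be exponentially large.

\subsection{Ascending paths}\label{Paths}

Let $\Sigma=[0,3]\times[0,\pi]$, with coordinates $(r,\theta)$. In each of the two cases, we specify the base $B$, the variables $w,z$ as functions on $B$, a map $\jmath:\Sigma\to B$, a function $f_0$ and an integer $p$.
\begin{itemize}
\item[($\R$)] $w=x_1+ix_2$, \ $z=\bar w^2$, \ $B=\{|w|<4\}$, \ $\jmath(r,\theta)=re^{i\theta}$, \ $f_0=1$, \ $p=8$.
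\item[($\C$)] $(x_1,x_2)=(\sigma,w)$, \ $z=\sigma^2$, \ $B=\{\frac12<|\sigma|<2,\ |w|<4\}$, \ $\jmath(r,\theta)=(e^{-i\theta},re^{i\theta})$, \ $f_0=\sigma^6$, \ $p=4$.
\end{itemize}
We regard $\Phi$ and the $c_k$ as complex-valued objects on $B$. In both cases, (\ref{Phi}) gives
\begin{equation}\label{Pullback}
\jmath^*\Phi=-r^2e^{2i\theta}-r^p,\qquad
\jmath^*c_0=\Big(e^{i\theta}+\frac p2\,r^{p-2}e^{-i\theta}\Big)dr+ire^{i\theta}d\theta .
\end{equation}
Call a path in $B$ \emph{ascending} if $\Re\Phi$ does not decrease along it. On $\Sigma$ this function is
$$u=-r^2\cos2\theta-r^p .$$
Let $r_*\in(0,1)$ be the point where $r^2-r^p$ is maximal. Fix a smooth function $\vartheta:[0,3]\to[0,\pi/2]$ with $\vartheta=0$ on $[0,2]$, $\vartheta(3)=\pi/2$ and $0\le\vartheta'\le2$. For $\varrho\in[0,3]$, let $\gamma^+_\varrho$ be the image under $\jmath$ of the concatenation of three paths:
\begin{enumerate}
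\item the path $(r,\vartheta(r))$, where $r$ runs from $3$ down to $\varrho$;
\item the path $(\varrho,\theta)$, where $\theta$ runs from $\vartheta(\varrho)$ to $\pi/2$;
\item the path $(r,\pi/2)$, where $r$ runs from $\varrho$ to $r_*$.
\end{enumerate}
We run through each piece by means of a fixed smooth step function that is constant near the ends. The family is then smooth in $(\varrho,\tau)$. Define $\gamma^-_\varrho$ in the same way, after the reflection $\theta\mapsto\pi-\theta$.

\begin{lem}\label{Ascending}
The paths $\gamma^\pm_\varrho$ are ascending and all have the same endpoints. Moreover $\gamma_3^+=\gamma_3^-$, and the third pieces of $\gamma_0^+$ and $\gamma_0^-$ coincide.
\end{lem}

\begin{proof}
Only the first claim needs proof. As $u$ is invariant under the reflection, we consider $\gamma^+_\varrho$. We have
$$\frac{d}{dr}\,u(r,\vartheta(r))=-2r\cos2\vartheta+2r^2\vartheta'\sin2\vartheta-pr^{p-1}.$$
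This is $\le0$ for $r\le2$, where $\vartheta=0$. For $r\ge2$ it is at most $2r+4r^2-4r^3<0$. So the first piece is ascending. The second is ascending because $-\cos2\theta$ increases on $[0,\pi/2]$. The third is ascending because $r^2-r^p$ increases on $[0,r_*]$ and decreases on $[r_*,3]$.
\end{proof}

\subsection{Almost Poisson structures that are far from all Poisson structures}

Let $F$ be the open unit ball in $\C\times\K^e$, $e\ge0$, with coordinates $y=(\Lambda,\zeta)$. In case ($\R$) we regard $\C$ as $\R^2$. For $\h>0$ and a complex-valued $1$-form $c$ on $B$, define vector fields $V_1,V_2$ on $B\times F$ by
\begin{equation}\label{Model}
V_jx_i=\delta_{ij},\qquad V_j\zeta=0,\qquad V_j\Lambda=-\h^{-1}\Lambda\,\p_j\Phi+\h\,c(\p_j).
\end{equation}
Their bracket annihilates $x$ and $\zeta$, and
\begin{equation}\label{Bracket}
[V_1,V_2]\Lambda=(\h\,dc+d\Phi\wedge c)(\p_1,\p_2).
\end{equation}
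If $c$ is a truncation of the series in Lemma \ref{Cocycle}, the bivector field $f_0V_1\wedge V_2$ thus satisfies the Jacobi identity up to as high a power of $\h$ as we wish. We denote the $C^1$ norm by $\|\cdot\|$.

\begin{prop}\label{Core}
For every $C>0$ there is $\h_0>0$ with the following property. If $0<\h<\h_0$ and $\|c-c_0\|\le C\h$, then there is no Poisson structure $\Pi$ on $B\times F$ such that
$$\|\Pi-f_0\,V_1\wedge V_2\|\le C\h^3 .$$
\end{prop}

\begin{proof}
Suppose that $\Pi$ exists. Below, $\h$ is small, and the implied constants depend only on $C$ and on the fixed data.

\emph{Step 1: the coupling data.} We have $f=f_0+O(\h^3)$ and $V_j=O(\h^{-1})$ in the $C^1$ norm, and $|f_0|$ is bounded below. So (\ref{Coupling}) gives
\begin{equation}\label{Estimates}
\|H_j-V_j\|=O(\h^2),\qquad \sup|\nu|=O(\h),\qquad \sup|f^{-2}d_yf|=O(\h^3).
\end{equation}
The last estimate uses $d_yf_0=0$.

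\emph{Step 2: transport along ascending paths.} Let $\gamma$ be one of the paths $\gamma^\pm_\varrho$. A lift of $\gamma$ satisfies
\begin{equation}\label{Lift}
\dot\Lambda=-\h^{-1}\Lambda\,\tfrac{d}{d\tau}\Phi(\gamma)+\h\,c_0(\dot\gamma)+O(\h^2),\qquad\dot\zeta=O(\h^2).
\end{equation}
Since $\Re\frac{d}{d\tau}\Phi(\gamma)\ge0$, we get $\frac d{d\tau}|y|^2\le O(\h)\,|y|$. Hence every lift that starts in the ball $|y|\le\frac12$ exists on all of $[0,1]$. By (\ref{Estimates}), a solution $\delta y=(\delta\Lambda,\delta\zeta)$ of the linearized equation satisfies
$$\tfrac{d}{d\tau}\delta\Lambda=-\h^{-1}\delta\Lambda\,\tfrac{d}{d\tau}\Phi(\gamma)+O(\h^2)|\delta y|,\qquad\tfrac{d}{d\tau}\delta\zeta=O(\h^2)|\delta y| .$$
Thus $\frac d{d\tau}|\delta y|^2\le O(\h^2)|\delta y|^2$, and the operators $A_{\varrho,\tau}$ have norm at most $2$.

\emph{Step 3: two lifts that meet.} By Steps 1 and 2, the right-hand side of (\ref{ODE}) is defined and is $O(\h^4)$ on the ball $|y|\le\frac12$, for both families $\gamma^\pm$. Let $y^\pm(\varrho)$ be the solutions with $y^\pm(3)=0$. They exist on $[0,3]$ and are $O(\h^4)$. By Lemma \ref{Homotopy} and because $\gamma_3^+=\gamma_3^-$, the lifts of $\gamma_0^+$ and $\gamma_0^-$ that start at $y^+(0)$ and $y^-(0)$ have the same endpoint. The third pieces of these two paths coincide and start at $q=\jmath(0,\pi/2)$. By uniqueness of solutions of ordinary differential equations, the $\Lambda$-coordinates of the two lifts at the beginning of the third piece are equal:
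\begin{equation}\label{Equal}
\Lambda^+=\Lambda^- .
\end{equation}

\emph{Step 4: the same lifts do not meet.} Let $\beta^\pm$ consist of the first two pieces of $\gamma_0^\pm$. These paths are ascending and end at $q$, where $\Phi=0$. So $|e^{\Phi/\h}|\le1$ along them, and variation of constants in (\ref{Lift}) gives
$$\Lambda^\pm=\h\int_{\beta^\pm}e^{\Phi/\h}c_0+O(\h^2).$$
We evaluate the integral by means of (\ref{Pullback}). The second piece lies in $\{r=0\}$ and contributes $0$. On the part $r\ge2$ of the first piece we have $u\le-4$, so its contribution is exponentially small. On the remaining part, $r$ runs from $2$ to $0$, with $\theta=0$ for $\beta^+$ and $\theta=\pi$ for $\beta^-$. This part contributes
$$\mp\int_0^2e^{-(r^2+r^p)/\h}\Big(1+\frac p2\,r^{p-2}\Big)dr=\mp\frac12\sqrt{\pi\h}\,\big(1+o(1)\big).$$
Therefore $\Lambda^--\Lambda^+=\sqrt\pi\,\h^{3/2}(1+o(1))$, which contradicts (\ref{Equal}).
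\end{proof}

\noindent{\bf Remark 2.} The linear version of the argument explains the mechanism. If $c=c_0+O(\h)$ were an exact solution of (\ref{Closed}), the form $e^{\Phi/\h}c$ would be closed, and its integral over $\jmath(\p\Sigma)$ would vanish. But $\Re\Phi\le0$ on this loop, and Laplace's method shows that the integral is asymptotic to $\sqrt{\pi\h}$. A solution up to $O(\h^\infty)$ escapes the contradiction, because $e^{\Phi/\h}$ is exponentially large in part of the interior of $\Sigma$. Proposition \ref{Core} says that nonlinear perturbations do not help, even those that raise the rank.

\section{Formal, smooth and analytic structures}

\subsection{Poisson structures: comparison of formal and smooth jets}

We use the data of case ($\R$). Here $\p_j\Phi$ has degree $7$ in $(x_1,x_2)$, and by (\ref{Monomials}) the coefficients of $c_k$ have degree at most $10k+6$.

Let $(t,W,L)$ be coordinates on $\R^5=\R\times\C\times\C$, with $W=W_1+iW_2$. In (\ref{Model}) we substitute
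$$w=W/t,\qquad\Lambda=L/t,\qquad\h=t^{12},\qquad c=\sum_k\h^kc_k,$$
and we set $V_jt=0$ and $X_j=t^{20}V_j$. Explicitly,
\begin{equation}\label{X}
X_jt=0,\qquad X_jW_i=t^{21}\delta_{ij},\qquad
X_jL=-t^8L\,(\p_j\Phi)(W/t)+\sum_{k\ge0}t^{33+12k}\,c_k(\p_j)(W/t).
\end{equation}
The first term of $X_jL$ is a polynomial divisible by $tL$. The $k$-th term of the sum is a polynomial divisible by $t^{27+2k}$. So $X_1,X_2$ are real formal vector fields on $\R^5$. Their coefficients are series in $t$, without constant term, whose coefficients are polynomials in the other variables. By (\ref{Closed}) and (\ref{Bracket}), they commute.

\begin{theo}\label{Smooth}
Let $d\ge5$. No smooth Poisson structure defined near the origin of $\R^d=\R^5\times\R^{d-5}$ has the same $200$-jet as the formal Poisson structure $X_1\wedge X_2$. In particular, $X_1,X_2$ are not the Taylor series of commuting smooth vector fields.
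\end{theo}

\begin{proof}
Suppose that $\Pi$ is such a structure. Truncating the series $c$ at a sufficiently high order, we obtain a polynomial bivector field $\Pi^\flat=t^{40}V_1\wedge V_2$ with the same $200$-jet as $\Pi$. For small $\e>0$, embed $B\times F$ into $\R^d$, with $e=d-4$ and $\zeta=(\zeta_0,\zeta')$, by
$$\psi_\e(w,\Lambda,\zeta_0,\zeta')=(t,\ tw,\ t\Lambda,\ t\zeta'),\qquad\text{where}\quad t=\e+\e^{61}\zeta_0 .$$
Put $\h=\e^{12}$, and let $V_1^\h,V_2^\h$ be the vector fields (\ref{Model}) for this constant value of $\h$ and the truncated series $c=c_0+O(\h)$. The Addendum below shows that
$$\|\e^{-40}\psi_\e^*\Pi^\flat-V_1^\h\wedge V_2^\h\|=O(\h^3)\qquad\text{and}\qquad\|\e^{-40}\psi_\e^*(\Pi-\Pi^\flat)\|=O(\h^3).$$
Since $\e^{-40}\psi_\e^*\Pi$ is a Poisson structure, this contradicts Proposition \ref{Core} for small $\e$. The last claim follows from Example 1.
\end{proof}

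\noindent{\bf Addendum.} In the $C^1$ norm on $B\times F$ we have $t/\e=1+O(\e^{60})=1+O(\h^5)$, and $V_1^\h\wedge V_2^\h=O(\h^{-2})$. Replacing $t$ by $\e$ in the coefficients of $\e^{-40}t^{40}V_1\wedge V_2$ therefore causes an error $O(\h^3)$. This is the first estimate.

For the second, note that $\psi_\e$ and its first derivatives are $O(\e)$. So the coefficients of $\Pi-\Pi^\flat$, composed with $\psi_\e$, are $O(\e^{201})$ in the $C^1$ norm. The entries of the inverse Jacobian matrix of $\psi_\e$ are $O(\e^{-61})$ in the same norm. The second quantity is thus $O(\e^{201-122-40})=O(\e^{39})$, and $\h^3=\e^{36}$.\medskip

The variable $t$ can also be read as a deformation parameter.

\begin{cor}\label{Family}
Every manifold $M$ of dimension $\ge4$ carries a compactly supported formal Poisson structure $\pi=\sum_{k\ge1}t^k\pi_k$ that is not congruent, modulo $t^{201}$, to the Taylor expansion of any smooth family of Poisson structures on $M$.
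\end{cor}

\begin{proof}
Choose a chart of $M$ whose first four coordinates are $(W,L)$, and a function $\chi$ with compact support in the chart that equals $1$ near the origin. By Example 1, $\pi=\chi X_1\wedge X_2$ is a formal Poisson structure. A smooth family congruent to $\pi$ would be a Poisson structure on an open subset of $\R\times M$, with Casimir function $t$, having the $200$-jet of $X_1\wedge X_2$.
\end{proof}

\noindent{\bf Remark 3.} Formal families of diffeomorphisms can be realized locally by Borel's theorem, so the same holds for every formal Poisson structure that is gauge equivalent to $\pi$. Hence, in Kontsevich's classification \cite{Kon03}, some equivalence classes of star products correspond to no smooth family of Poisson structures.

\subsection{Poisson structures: comparison of smooth and analytic jets}

Let $(s,Y,L)$ be coordinates on $\R^3$. We now substitute $w=Y/s^3$ and $z=s^2$, so that $\Phi$ becomes
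$$\varphi=-\frac{Y^2}{s^6}-\frac{Y^4}{s^8}.$$
By (\ref{Monomials}), the form $s^6c_k$ becomes a polynomial form in $(s,Y)$ that is divisible by $s^{2k}$. Hence the sum $\hat c=\sum_kc_k$ is a Laurent series in $s$, and Lemma \ref{Cocycle} gives $d\hat c+d\varphi\wedge\hat c=0$.

For a $1$-form $c$ in the variables $(s,Y)$, set
\begin{equation}\label{Omega}
\omega_c=s^{16}\big(d\lambda+\lambda\,d\varphi-c\big)=s^9dL+L\,(s^9d\varphi-7s^8ds)-s^{16}c,\qquad\text{where }\lambda=L/s^7 .
\end{equation}
Define a bivector field $\Pi_c$ by $\{a,b\}\,ds\wedge dY\wedge dL=da\wedge db\wedge\omega_c$. It is Poisson if and only if $\omega_c\wedge d\omega_c=0$, and this holds whenever $dc+d\varphi\wedge c=0$. Since $s^9d\varphi$ is polynomial, $\Pi_{\hat c}$ is a formal Poisson structure on $\R^3$.

\begin{theo}\label{Analytic}
The formal Poisson structure $\Pi_{\hat c}$ is the Taylor series of a smooth Poisson structure on $\R^3$. For $d\ge3$, no real analytic Poisson structure near $0\in\R^d$, and no holomorphic Poisson structure near $0\in\C^d$, has the same $20$-jet as $\Pi_{\hat c}$.
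\end{theo}

In dimension $\le2$ every bivector field is Poisson, so every jet is the jet of a polynomial Poisson structure. Artin approximation therefore holds for Poisson structures in dimension $d$ if and only if $d\le2$.

\begin{proof}
\emph{Smooth realization.} By Borel's theorem with parameters, there is a smooth $1$-form $\alpha$ on $\R^2$ whose expansion along $s=0$ is $s^6\hat c$. Put $\tilde c=s^{-6}\alpha$. Then $d\tilde c+d\varphi\wedge\tilde c$ extends to a smooth $2$-form $\eta$ that is flat along $s=0$.

We correct $\tilde c$ by integrating along the level curves of $\varphi$. Write
$$\varphi=-g^2,\qquad g=s^{-4}\,Y\sqrt{s^2+Y^2}.$$
For $s\neq0$ we have $\p_Yg\ge|s|^{-3}$. So $(s,g)$ are coordinates on $\{s\ne0\}$. On the region $\Omega=\{0<|s|\le1,\ |Y|\le1\}$, every derivative of this change of coordinates, and of its inverse, is bounded by a power of $1/|s|$. Call a function on $\Omega$ \emph{negligible} if it is $O(|s|^N)$ for all $N$, together with all its derivatives. This notion is the same in both coordinate systems. In particular $\eta=\tilde\eta\,ds\wedge dg$ with $\tilde\eta$ negligible.

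For fixed $Y$, the function $|g|$ does not increase with $|s|$. Hence, if $g$ is kept fixed and $|s|$ decreases, then $|Y|$ does not increase, and we stay in $\Omega$. Therefore
$$b(s,g)=-\int_0^s\tilde\eta(s',g)\,ds'$$
is negligible. The form $b\,dg$ extends smoothly across $s=0$ and is flat there. Since $d\varphi\wedge dg=0$, the form $c=\tilde c+b\,dg$ satisfies $dc+d\varphi\wedge c=0$. So $\Pi_c$ is a smooth Poisson structure near the origin, with Taylor series $\Pi_{\hat c}$. In dimension $3$, a Poisson structure remains Poisson when multiplied by a function, so a cutoff extends it to $\R^3$.

\emph{No analytic realization.} By complexification it suffices to exclude a holomorphic Poisson structure $\Pi$ with the given $20$-jet. Let $\Pi^\flat$ be the polynomial bivector field obtained from a truncation of $\hat c$, long enough for $\Pi^\flat$ to have the same $20$-jet. We use the data of case ($\C$), with $e=d-3$. Embed $B\times F$ into $\C^d$ by
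$$\psi_\e(\sigma,w,\Lambda,\zeta)=\e\cdot(\sigma,\ \sigma^3w,\ \sigma^7\Lambda,\ \zeta),$$
and put $\h=\e^4$. Then $Y/s^3=\e^{-2}w$, $s^2=\e^2\sigma^2$ and $\lambda=\e^{-6}\Lambda$. As $\Phi$ has weight $2$ and $c_k$ has weight $1-2k$, the form (\ref{Omega}) and the volume form pull back to
$$\e^{10}\sigma^{16}\Big(d\Lambda+\h^{-1}\Lambda\,d\Phi-\h\sum_k\h^kc_k\Big)\qquad\text{and}\qquad\e^3\sigma^{10}\,d\sigma\wedge dw\wedge d\Lambda ,$$
where the sum is finite. Hence $\e^{-7}\psi_\e^*\Pi^\flat=\sigma^6\,V_1\wedge V_2$, with $V_j$ as in (\ref{Model}) and $c=c_0+O(\h)$. Since $\psi_\e$ is $\e$ times a fixed embedding,
$$\|\e^{-7}\psi_\e^*(\Pi-\Pi^\flat)\|=O(\e^{21-2-7})=O(\h^3).$$
For small $\e$, this contradicts Proposition \ref{Core}.
\end{proof}

\subsection{Lie infinity algebras and Lie $n$-algebroids: comparison of objects}

Let $\fg=\fg^0\oplus\fg^1=\R^2\oplus\R^5$ be the Lie infinity algebra defined by $Q=\xi^1X_1+\xi^2X_2$, with $X_j$ as in (\ref{X}). Its differential vanishes, because the $X_j$ vanish at the origin.

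\begin{theo}\label{LieIII}
There is no Lie $n$-algebroid, for any $n$ and over any base $M$, whose Taylor expansion $\fl_x$ at some point $x\in M$ is quasi-isomorphic to $\fg$.
\end{theo}

\begin{proof}
Suppose that there is one. By the minimal model theorem \cite[Section 4]{Kon03}, there is a Lie infinity quasi-isomorphism $\Psi:\fl_x\to\fg$. It pulls the coordinates of $\R^5$ back to five formal functions at $x$, and $\xi^1,\xi^2$ back to two formal sections of $E_{-1}^*$. By Borel's theorem, choose smooth functions $y^1,\dots,y^5$ and smooth sections $\phi^1,\phi^2$ of $E_{-1}^*$ with these Taylor series. Since $\Psi^*$ commutes with the differentials, every section $e$ of $E_{-1}$ satisfies
\begin{equation}\label{Anchor}
\rho(e)\,y^i=\sum_j\phi^j(e)\,X_j^i(y)\qquad\text{as Taylor series at }x .
\end{equation}
This is the anchor condition for morphisms of \cite{BP13}.

The linear part of $\Psi$ identifies the cohomology of (\ref{Tangent}) with $\fg$. So $dy:T_xM\to\R^5$ is onto with kernel $\operatorname{im}\rho_x$, and $\phi_x:\ker\rho_x\to\R^2$ is onto with kernel $\ell_1(E_{-2,x})$. Complete $y$ to a chart $(y,v)$ centered at $x$, with $v\in\R^k$. The bundle map
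$$(\phi,\ dv\circ\rho):E_{-1}\to\R^2\oplus\R^k$$
is then onto near $x$, and its kernel at $x$ is $\ell_1(E_{-2,x})$. Choose local sections $e_1,e_2,b_1,\dots,b_k$ of $E_{-1}$ that are mapped to the standard basis. Together with the image of $\ell_1$, they span $E_{-1}$ near $x$. Since $\rho\circ\ell_1=0$, the involutive module $\rho(\Gamma(E_{-1}))$ is generated near $x$ by $Y_j=\rho(e_j)$, $j=1,2$, and by the $\rho(b_a)$.

By construction $Y_jv=0$ and $\rho(b_a)v^{a'}=\delta_a^{a'}$. Write $[Y_1,Y_2]$ in terms of the generators and apply it to $v$. We see that the coefficients of the $\rho(b_a)$ vanish, so $[Y_1,Y_2]$ is a combination of $Y_1$ and $Y_2$. These two vector fields are tangent to the $5$-dimensional slice $v=0$, on which $Y_1\wedge Y_2$ is therefore a smooth Poisson structure. By (\ref{Anchor}), its Taylor series is $X_1\wedge X_2$. This contradicts Theorem \ref{Smooth}.
\end{proof}

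\noindent{\bf Remark 4.} A finite-dimensional Lie $n$-groupoid differentiates to a Lie $n$-algebroid \cite{LRWZ,CdH26}. Hence $\fg$ is not quasi-isomorphic to the tangent Lie infinity algebra of any such groupoid at any of its objects. The theorem of Rogers and Wolfson \cite{RW24} thus cannot be extended from degrees $\le0$ to degrees $\le1$.\medskip

The targets of AKSZ sigma models are symplectic Lie $n$-algebroids. For $n=1$ these are Poisson manifolds, and for $n=2$ they are Courant algebroids \cite{Roy02}.

\begin{cor}\label{AKSZ}
For every $n\ge1$, there is a formal symplectic Lie $n$-algebroid on $\R^5$ that is not isomorphic to the Taylor expansion of a smooth symplectic Lie $n$-algebroid.
\end{cor}

\begin{proof}
For $n=1$ this is Theorem \ref{Smooth}, since formal changes of coordinates are realized by smooth ones. For $n\ge2$, take the shifted cotangent bundle $T^*[n]$ of the formal Q-manifold defined by $\fg$, with the cotangent lift of $Q$. In a smooth realization, Borel's theorem provides coordinates and two sections of $E_{-1}$ whose anchors $Y_1,Y_2$ have the Taylor series $X_1,X_2$.

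The anchor has rank $\le2$ everywhere. For $n\ge3$ this is because $E_{-1}$ has rank $2$. For $n=2$, the bundle $E_{-1}$ is a Courant algebroid of rank $4$, and the identity $\rho\rho^*=0$ says that the image of $\rho^*$ is isotropic. Since $[Y_1,Y_2]$ lies in the image of the anchor, we get $Y_1\wedge Y_2\wedge[Y_1,Y_2]=0$. So $Y_1\wedge Y_2$ is Poisson, which contradicts Theorem \ref{Smooth}.
\end{proof}

\noindent{\bf Remark 5.} The rank $2$ in Theorem \ref{LieIII} is optimal among Lie algebroids, because a Lie algebroid of rank $1$ is locally just a vector field. We have not tried to minimize the orders $20$ and $200$. Our results do not decide whether every formal Poisson structure in dimension $3$ or $4$ is the Taylor series of a smooth one.

\end{document}
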